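# The highest root of the Gaussian mixture likelihood: consistency, and the exact threshold for BIC

Claude

*Autonomous unpublished manuscript*

**Abstract.** The likelihood of a Gaussian mixture with unknown covariance matrices is unbounded. A standard response is to discard degenerate solutions, keep the highest remaining local maximum, and choose the number of components by BIC. We determine the asymptotic behaviour of this procedure in every fixed dimension $d$. With the correct number of components, the highest local maximum is strongly consistent and efficient, without any constraint or penalty. Each superfluous component raises it by $d(d+1)\log n+O_P(\log\log n)$, so BIC is inconsistent. If every component must have rounded size at least $m$, then BIC is consistent exactly when $m\ge4$ for $d=1$, and $m\ge d+5$ for $d\ge2$. This holds with no bound on the means, the covariances or the number of components.

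## 1. The problem and the results

Let $f_\theta=\sum_{j=1}^k\alpha_j\varphi_j$, where the weights $\alpha_j>0$ sum to one and $\varphi_j$ is the $N(\mu_j,\Sigma_j)$ density on $\mathbb R^d$, with $\Sigma_j$ positive definite. Let $X_1,X_2,\dots$ be i.i.d. from $f_0=f_{\theta_0}$, which has $k_0$ distinct components. Put
$$\ell(\theta)=\sum_{i=1}^n\log f_\theta(X_i),\qquad \Lambda(\theta)=\ell(\theta)-\ell(\theta_0).$$
A *root* is a critical point of $\ell$, or equivalently a fixed point of the EM algorithm. For $k\ge2$ we have $\sup\ell=\infty$. There are also "spurious" local maxima, in which one component fits a few nearly coplanar points [1, 5, 14]. We answer two questions.

1. Is the highest local maximum consistent?
2. Does BIC, evaluated at that maximum, find $k_0$?

### Previous results

Kiefer [11], Peters and Walker [16], and Redner and Walker [17] proved that *some* root near $\theta_0$ is consistent and efficient. This local theory does not compare that root with roots whose covariances approach singularity.

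Global consistency is known for modified procedures. These use variance-ratio constraints (Hathaway [9]), a scale floor $e^{-n^\delta}$ with $0<\delta<1$ (Tanaka and Takemura [19]), penalties (Chen, Tan and Zhang [4]; Chen and Tan [3]), or a different rule for ranking roots (Seo and Kim [18]). Chen and Tan [3, §3] call the highest nondegenerate local maximum the "ratified MLE" and note that it "lacks solid theoretical support". The survey [2, §3.2] refers to the local theory for it.

Keribin [10] proved consistency of BIC for mixtures under compactness and regularity assumptions. Gassiat and van Handel [7] proved strong consistency for location mixtures with no bound on the order. In the Gaussian case they assume a known covariance and restrict the means to a ball of radius $o(\sqrt{\log n})$. Nguyen and Nguyen [15] allow unknown covariances in a compact set, with penalties of larger order than $\log n$. These results all exclude spurious maxima by assumption.

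I know of no earlier answer to either question for the unrestricted model.

### New results

**Theorem 1.** Almost surely, for all large $n$:

(a) At every root, with any number of components, all covariance eigenvalues are at least $n^{-A}$, where $A$ depends only on $d$.

(b) For $k=k_0$, the highest root $\hat\theta_n$ is unique up to labels and is a strict local maximum.

(c) For $k_0\le k\le n$, every highest $k$-component root has squared Hellinger distance at most $Ck\log n/n$ from $f_0$.

Moreover, with suitable labels, $\hat\theta_n\to\theta_0$ almost surely and $\sqrt n(\hat\theta_n-\theta_0)\Rightarrow N(0,I(\theta_0)^{-1})$, where $I$ is the Fisher information.

Call $N_j=n\alpha_j$ the *size* of component $j$. For an integer $m\ge0$, let $M_{k,m}$ be the largest value of $\ell$ among $k$-component roots with all $N_j\ge m-\frac12$, or $-\infty$ if there are none. Thus $m=0$ means no restriction. Theorems 2 and 3, and their proofs, are unchanged if "roots" is replaced by "local maxima" in this definition. Set
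$$m^*=\max(m,d+1),\qquad \gamma_m=\frac{d\,m^*}{m^*-d}.$$
In particular $\gamma_0=d(d+1)$.

For $K\in\{k_0+1,k_0+2,\dots,\infty\}$, consider the criterion
$$M_{k,m}-\lambda k\log n,\qquad 1\le k\le K. \tag{1}$$
We call it *consistent* if $k_0$ is its unique maximizer with probability tending to one. BIC is the case $\lambda=p/2$, where $p=(d+1)(d+2)/2$ is the number of parameters per component.

**Theorem 2.** For fixed $k>k_0$ and $m\ge0$,
$$M_{k,m}-\ell(\theta_0)=(k-k_0)\,\gamma_m\log n+O_P(\log\log n).$$
For finite $K$, criterion (1) is consistent if and only if $\lambda>\gamma_m$. If $\lambda<\gamma_m$, it selects $K$ with probability tending to one.

Since $p/2<d(d+1)$, unrestricted BIC asymptotically selects the largest order offered, for every true mixture and in every dimension.

**Theorem 3.** Let $m_1=4$, and let $m_d=d+5$ for $d\ge2$. For every $K>k_0$, including $K=\infty$, BIC is consistent if and only if $m\ge m_d$.

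These theorems concern the highest root itself. A search from finitely many EM starting points need not find it.

### Method

We use the key idea of Tanaka and Takemura [19]. A narrow component is negligible outside a small set, and such a set contains few observations. Narrow components also cannot replace any of the $k_0$ true ones.

Their argument assumes a floor on the scales. We show that the likelihood equations supply one, because at a root every component must cover $d+1$ observations. We then sharpen the counting until it gives the exact coefficient of $\log n$.

## 2. Preliminaries

Write $L=\log n$, $B=\{x:|x|\le L\}$, and $P_0$ for the law of $X_1$. For $f\ge0$ put $h(f)^2=\int(\sqrt f-\sqrt{f_0})^2$. For a Gaussian density $\varphi$ put
$$v(\varphi)=(\det\Sigma)^{1/2},\qquad \rho_\varphi(x)=|\Sigma^{-1/2}(x-\mu)|,$$
and write $v_j,\rho_j$ for component $j$.

Throughout, $n$ is large, and "whp" means on an event of probability tending to one. Positive constants $c,C$ may change from line to line. They depend only on $f_0$ and on quantities declared fixed.

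**The maxima exist.** For given data, $\ell$ is smooth and definable in the real exponential field, which is o-minimal [21]. Its set of critical values is therefore a finite union of points and intervals. By Sard's theorem it is finite. So every nonempty set of $k$-component roots has a highest element.

**Local theory** [11, 16, 17]. The matrix $I(\theta_0)$ is positive definite. Fix a small closed ball $\mathcal U$ around $\theta_0$ in the $k_0$-component parameter space. By the uniform law of large numbers, almost surely for large $n$, $\ell$ is strictly concave on $\mathcal U$ and
$$\max_{\partial\mathcal U}\Lambda\le-cn. \tag{2}$$
Thus $\mathcal U$ contains exactly one root $\tilde\theta_n$. It is strongly consistent and efficient, and $0\le\Lambda(\tilde\theta_n)=O_P(1)$.

**Fewer components do not suffice.** We have
$$\inf\{h(f_\theta):\theta\text{ has fewer than }k_0\text{ components}\}>0. \tag{3}$$
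Otherwise take a sequence of such mixtures converging to $f_0$ in $L^1$, with convergent weights. A component whose limiting weight is positive is bounded by a constant multiple of the mixture. It is therefore tight and uniformly integrable, so a subsequence converges to a nonsingular Gaussian. The limit represents $f_0$ with fewer than $k_0$ components, contradicting identifiability [23].

**A good event.** Let $\Delta$ be the minimum of $|\det(X_{i_1}-X_{i_0},\dots,X_{i_d}-X_{i_0})|$ over distinct indices at most $n$. Let $\Omega_n$ be the event
$$X_i\in B\ \text{ and }\ f_0(X_i)\ge n^{-4}\ \text{ for all }i\le n,\qquad \Delta\ge n^{-d(d+3)}.$$
Each determinant is a product of $d$ distances, each from a point to the affine span of its predecessors. A slab of width $s$ has $P_0$-probability at most $Cs$. So a given determinant is at most $\varepsilon$ with probability at most $C\varepsilon^{1/d}$. Hence
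$$P(\Omega_n^c)\le ne^{-cL^2}+n^{-3}|B|+Cn^{-2},$$
and almost surely $\Omega_n$ holds for all large $n$.

## 3. Roots cannot be very narrow

Let $\mathcal S$ be the set of Gaussians with $|\mu|\le L$ and all covariance eigenvalues in $[n^{-A},L^2]$. Let $\mathcal S_k$ be the set of $k$-component parameters whose components lie in $\mathcal S$.

**Lemma 4.** Let $\theta$ be a root and $f_{\min}=\min_i f_\theta(X_i)$. For every $j$, at least $d+1$ observations satisfy
$$\rho_j(X_i)^2\le T_j^2:=4\log^+\frac{4}{f_{\min}v_j}. \tag{4}$$
For a suitable $A=A(d)$, on $\Omega_n$ every component of every root lies in $\mathcal S$.

*Proof.* Put $w_{ij}=\varphi_j(X_i)/(nf_\theta(X_i))$ and $z_{ij}=\Sigma_j^{-1/2}(X_i-\mu_j)$. The likelihood equations are
$$\sum_i w_{ij}=1,\qquad \sum_iw_{ij}z_{ij}=0,\qquad \sum_iw_{ij}z_{ij}z_{ij}^\top=I_d. \tag{5}$$
With $y_{ij}=(1,z_{ij})$, they say that $\sum_iw_{ij}y_{ij}y_{ij}^\top=I_{d+1}$. Since $(1+s^2)e^{-s^2/2}\le2e^{-s^2/4}$,
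$$\sum_{i:\,|z_{ij}|>T_j}w_{ij}|y_{ij}|^2\le\frac{2e^{-T_j^2/4}}{f_{\min}v_j}\le\frac12 .$$
The remaining vectors $y_{ij}$ must therefore span $\mathbb R^{d+1}$. This proves (4), and Hadamard's inequality then gives
$$\Delta\le(2T_j)^dv_j. \tag{6}$$

Now assume $\Omega_n$. By (5), $\mu_j$ and $\Sigma_j$ are the mean and covariance of a distribution on $B$. Hence $|\mu_j|\le L$ and $\Sigma_j\preceq L^2I$.

For each $i$ we have $\sum_j\alpha_jw_{ij}=1/n$, so some $j$ has $1/n\le w_{ij}\le1$. For that $j$, (5) gives $|z_{ij}|^2\le dn$, and thus
$$f_\theta(X_i)\ge\varphi_j(X_i)/n\ge n^{-1}(2\pi L^2)^{-d/2}e^{-dn/2}.$$
So $f_{\min}\ge e^{-Cn}$. Any component with $v_j\le1$ therefore has $T_j^2\le Cn\,v_j^{-1/d}$, and (6) gives $v_j\ge cn^{-d}\Delta^2$. Finally, the smallest eigenvalue of $\Sigma_j$ is at least $v_j^2L^{-2(d-1)}$. ∎

The next lemma is a standard bracketing argument, in the style of Wong and Shen [22].

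**Lemma 5.** Almost surely for large $n$, for all $k\le n$, $\theta\in\mathcal S_k$ and $i\le n$,
$$\Lambda(\theta)\le CkL-nh(f_\theta)^2,\qquad \sum_{i'\ne i}\log\frac{f_\theta}{f_0}(X_{i'})\le CkL. \tag{7}$$

*Proof.* On $[0,1]\times\mathcal S$, the function $\alpha\varphi(x)$ is $n^C$-Lipschitz in $(\alpha,\mu,\Sigma)$, uniformly for $x\in B$. So there is a deterministic family of at most $n^{Ck}$ functions $V$, vanishing off $B$, such that each $\theta\in\mathcal S_k$ has a $V$ with $f_\theta\le V\le f_\theta+2n^{-4}$ on $B$. For this $V$,
$$\int V\le1+\frac1n,\qquad \int\sqrt{Vf_0}\le1-\frac{h(f_\theta)^2}{2}+\frac1n .$$
By Markov's inequality and a union bound, with probability at least $1-n^{-3}$, all $V$ and $i$ satisfy
$$\prod_{i'}\sqrt{\frac V{f_0}(X_{i'})}\le n^{Ck}\Big(\int\sqrt{Vf_0}\Big)^n,\qquad \prod_{i'\ne i}\frac V{f_0}(X_{i'})\le n^{Ck}.$$
On $\Omega_n$ these imply (7). Sum the failure probabilities over $k\le n$ and apply Borel–Cantelli. ∎

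**Proof of Theorem 1.** Part (a) is Lemma 4.

Splitting a component into identical copies preserves (5). So for every $k\ge k_0$ there is a root with the same density as $\tilde\theta_n$, and a highest root has $\Lambda\ge0$. Lemmas 4 and 5 now give (c).

For $k=k_0$, part (c) and the compactness argument used for (3) show that all highest roots converge to $\theta_0$, up to labels. They eventually lie in $\mathcal U$, and so equal $\tilde\theta_n$. The remaining claims follow from the local theory. ∎

Together with (3), this also shows that for fixed $m$, almost surely for large $n$,
$$M_{k_0,m}=\ell(\tilde\theta_n),\qquad M_{k,m}\le\ell(\theta_0)-cn\quad(k<k_0). \tag{8}$$

## 4. A sharp bound on the likelihood

This section proves the following inequality, which is not restricted to roots.

**Proposition 6.** Fix $a\ge1$. Whp, for all $k\le L^a$ and all $\theta\in\mathcal S_k$,
$$\Lambda(\theta)\le d\sum_{j=1}^k\log\frac1{v_j}+Ck\log L .$$

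The first term pays for choosing a box around each component. Once the boxes are fixed, optimizing all the parameters gains only the second term.

### 4.1 Boxes

For each power of two $s\in[n^{-A/2},2L]$, fix a set of at most $C(L/s)^d$ pairs $(e',\beta)$ with the following property. For every unit vector $e$ and every $\beta_0\in[-L,L]$, some pair has $|e-e'|\le s/L$ and $|\beta-\beta_0|\le s$.

Let $\varphi\in\mathcal S$ have principal axes $e_1,\dots,e_d$ and standard deviations $\sigma_1,\dots,\sigma_d$. For each $l$, take the power of two $s_l\in[\sigma_l,2\sigma_l)$ and a pair $(e_l',\beta_l)$ approximating $(e_l,e_l\cdot\mu)$ at that scale. Call $Q=(s_l,e'_l,\beta_l)_{l\le d}$ the *label* of $\varphi$. Define
$$v_Q=\prod_ls_l,\qquad E_Q=\{x\in B:|e_l'\cdot x-\beta_l|\le2s_lL\text{ for all }l\}.$$
We consider only labels that occur. For all $x$,
$$|(e_l'\cdot x-\beta_l)-e_l\cdot(x-\mu)|\le s_l(1+|x|/L). \tag{9}$$
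We have $v(\varphi)\le v_Q\le2^dv(\varphi)$, and (9) gives
$$B\cap\{\rho_\varphi\le L\}\subset E_Q\subset\{\rho_\varphi\le6\sqrt d\,L\},\qquad P_0(E_Q)\le CL^dv_Q. \tag{10}$$
There are $O(L)$ scales and at most $n^C$ labels. Summing over each of the $d$ axes separately,
$$\sum_Qv_Q^d\le\Big(\sum_sC(L/s)^ds^d\Big)^d\le L^C. \tag{11}$$

Let $n_Q$ be the number of observations in $E_Q$.

**Lemma 7.** Fix $m\ge d+1$. Whp, every label satisfies
$$n_Q\le L^C(1+nv_Q), \tag{12}$$
$$n_Q\ge m\ \Longrightarrow\ d\log(1/v_Q)\le\gamma_mL+C\log L. \tag{13}$$

*Proof.* We have $\mathbb E e^{n_Q}\le e^{2nP_0(E_Q)}$. Markov's inequality and a union bound give (12).

By (10) and (11), the probability that some label with $v_Q\le v_*$ has $n_Q\ge m$ is at most
$$\sum_{v_Q\le v_*}(CnL^dv_Q)^m\le L^Cn^mv_*^{m-d}.$$
This tends to zero for $v_*=n^{-m/(m-d)}L^{-C'}$ with $C'$ large, which proves (13). ∎

### 4.2 Likelihoods of polynomial families

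Let $\psi(s)=s^2$ for $|s|\le1$, and $\psi(s)=2|s|-1$ otherwise. This function is convex, and $\psi(Rs)\le R^2\psi(s)$ for $R\ge1$. For a bounded function $u\ge-1$, write $P_0u=\int u\,dP_0$ and
$$G(u)=\sum_i\log(1+u(X_i))-nP_0u .$$
Then
$$\mathbb Ee^{G(u)}=(1+P_0u)^ne^{-nP_0u}\le1. \tag{14}$$

We use two classical facts.

- *Auerbach's lemma* [13]. A finite-dimensional normed space has a basis of unit vectors whose coordinate functionals have norm one.
- *Warren's bound* [20], in the form allowing zero signs [8]. Any $M$ real polynomials of degree at most $R$ in $q$ variables realize at most $(8eRM)^q$ sign vectors in $\{-,0,+\}^M$.

**Lemma 8.** Let $R\ge2$, and let $W$ be a linear space of bounded measurable functions with $\dim W\le R$. Let $\mathcal F$ be a subset of the image of a polynomial map $\mathbb R^q\to W$ of degree at most $R$. Suppose that every $u\in\mathcal F$ satisfies $u\ge-1$ and $nP_0\psi(u)\le R$. Then for every $t$,
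$$P\Big(\sup_{u\in\mathcal F}G(u)>t\Big)\le R^{15q}e^{1-t}+6Re^{-R}.$$

*Proof.* Identify functions that agree almost everywhere; as $W$ is finite-dimensional, this discards a single null set. Use the norm
$$\|u\|=\inf\{s>0:nP_0\psi(u/s)\le1\}.$$
Let $(g_l)$ be an Auerbach basis of $W$, and put $H=\sum_l|g_l|$. By convexity, each $u\in\mathcal F$ has $\|u\|\le R$. So its coordinates lie in $[-R,R]$, and $|u|\le RH$. Also $\|H\|\le R$, which gives $nP_0\psi(H)\le R^2$. With $S=\{H\le1/(2R)\}$, it follows that
$$nP_0(H^2\mathbf 1_S)\le R^2,\qquad nP_0(H\mathbf 1_{S^c})\le2R^3,\qquad nP_0(g_l^2\mathbf 1_S)\le1 .$$
Apply the exponential Markov inequality, using $e^s\le1+s+s^2$ for $|s|\le1$. Outside an event of probability at most $2Re^{1-R}+e^{-R^2}\le6Re^{-R}$,
$$\Big|\sum_i(g_l\mathbf 1_S)(X_i)-nP_0(g_l\mathbf 1_S)\Big|\le R\ \text{ for all }l,\qquad \sum_i(H^2\mathbf 1_S)(X_i)\le3R^2. \tag{15}$$

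Put $\eta=1/(11R^3)$. The coordinates $c_l$ of the given map are polynomials of degree at most $R$. Apply Warren's bound to the at most $23R^5$ polynomials $c_l-j\eta$ with $j\in\mathbb Z$ and $|j\eta|\le R$. Choose one member of $\mathcal F$ for each sign vector that occurs on $\mathcal F$. This gives at most $R^{15q}$ deterministic representatives. Every $u\in\mathcal F$ has a representative $u'$ whose coordinates differ from its own by at most $\eta$.

Let $\delta=u-u'$, so that $|\delta|\le\eta H$, and let $u^*=u'+\eta H\mathbf 1_{S^c}$. On $S^c$ we have $0\le u^*-u\le2\eta H$. On $S$ we have $u^*=u'$ and $|u'|\le\frac12$, so
$$\log(1+u)-\log(1+u^*)\le\frac{\delta}{1+u'}\le\delta+2\eta RH^2 .$$
Therefore, on the event (15),
$$\begin{aligned}G(u)-G(u^*)&\le\sum_i(\delta\mathbf 1_S)(X_i)-nP_0(\delta\mathbf 1_S)+2\eta R\sum_i(H^2\mathbf 1_S)(X_i)+2\eta\,nP_0(H\mathbf 1_{S^c})\\&\le\eta(R^2+6R^3+4R^3)\le1 .\end{aligned}$$
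Now apply (14) and Markov's inequality to each of the at most $R^{15q}$ functions $u^*$. ∎

### 4.3 Proof of Proposition 6

Since $v_j\le L^d$, the claimed bound is nonnegative when $C\ge d^2$. By Lemma 5 it thus suffices to treat parameters with $nh(f_\theta)^2\le CkL$. Fix $k$ and labels $Q_1,\dots,Q_k$, and consider all such $\theta\in\mathcal S_k$ with these labels.

Let $J\in[L^3,2L^3]$ be an even integer, and let $\mathsf T$ be the Taylor polynomial of $e^{-s}$ of degree $J$. For $0\le s\le18dL^2$,
$$0\le \mathsf T(s)-e^{-s}\le s^{J+1}/(J+1)!\le e^{-L^3}.$$
With $b_j=\alpha_j(2\pi)^{-d/2}/v_j\le n^C$, define
$$U_\theta=n^{-2}\mathbf 1_B+\sum_jb_j\mathbf 1_{E_{Q_j}}\mathsf T(\rho_j^2/2),\qquad u_\theta=U_\theta/f_0-1 .$$
By (10), component $j$ is at most $n^Ce^{-L^2/2}$ on $B\setminus E_{Q_j}$, and $\rho_j^2/2\le18dL^2$ on $E_{Q_j}$. Hence $f_\theta\le U_\theta\le f_\theta+2n^{-2}$ on $B$, while $U_\theta=0$ off $B$. In particular $nP_0u_\theta\le1$, and on $\Omega_n$,
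$$\Lambda(\theta)\le G(u_\theta)+1.$$

We check the hypotheses of Lemma 8.

- The functions $u_\theta$ lie in the span of $1$, $\mathbf 1_B/f_0$, and the products of $\mathbf 1_{E_{Q_j}}/f_0$ with monomials of degree at most $2J$. This space has dimension at most $L^C$.
- The function $u_\theta$ is a polynomial of degree at most $J+1$ in $q=k(p+1)$ variables: the $b_j$ and the coefficients of the quadratics $\rho_j^2$.
- Since $\psi(u)\le12(\sqrt{1+u}-1)^2$ for $u\ge-1$,
$$nP_0\psi(u_\theta)\le Cn\big(h(f_\theta)^2+n^{-2}|B|+P_0(B^c)\big)\le L^C .$$

So Lemma 8 applies with $R=L^{C_1}$, where we take $C_1\ge a+2$. Use it with
$$t=d\sum_j\log(1/v_{Q_j})+C_2k\log L,$$
and sum over all $k$-tuples of labels. By (11), for $C_2$ large the total failure probability is at most $L^{-k}+6n^{Ck}Re^{-R}$. The sum of this over $k\le L^a$ tends to zero. Since $v_{Q_j}\ge v_j$, the proposition follows. ∎

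## 5. The upper bound for roots

**Proposition 9.** Fix $m\ge0$ and $k>k_0$. Whp,
$$M_{k,m}-\ell(\theta_0)\le(k-k_0)\gamma_mL+Ck\log L. \tag{16}$$
If $m\ge d+1$ and $a\ge1$ is fixed, then whp (16) holds simultaneously for all $k_0<k\le L^a$, with $C$ independent of $k$.

*Proof.* Let $\theta$ be a root with all $N_j\ge m-\frac12$. We may assume $\Lambda(\theta)\ge0$. By Lemma 4, $\theta\in\mathcal S_k$. Let $Q_1,\dots,Q_k$ be its labels.

*Every box contains at least $m^*$ observations.* Suppose first that $m\le d$, so that $k$ is fixed. The second inequality in (7), with $\Lambda\ge0$, gives $\log(f_\theta/f_0)(X_i)\ge-CL$ for every $i$. On $\Omega_n$ this yields $f_{\min}\ge n^{-C}$. So $T_j^2\le CL\le L^2$ in (4), and (10) gives $n_{Q_j}\ge d+1$.

Now suppose $m\ge d+1$. By (5), $\sum_iw_{ij}\rho_j(X_i)^2=d$. Also $N_jw_{ij}\le1$, since this is the posterior probability that $X_i$ comes from component $j$. Markov's inequality and (10) give
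$$n_{Q_j}\ge N_j(1-d/L^2)>m-1. \tag{17}$$
Note that (17) needs no assumption on $k$ or on $\Lambda(\theta)$.

In both cases, Lemma 7 gives
$$d\log(1/v_j)\le\gamma_mL+C\log L\qquad\text{for every }j. \tag{18}$$

*At least $k_0$ components are not narrow.* Take $a=1$ if $k$ is fixed. Call component $j$ narrow if $v_j<L^{-a-d-1}$. Let $F$ be the union of the sets $\{\rho_j\le L\}$ over narrow $j$. It has volume at most $C/L$, and it carries at least half the mass of each narrow component.

By (7), $h(f_\theta)=o(1)$ uniformly in $\theta$ and $k$. The narrow components therefore have total weight at most
$$2\int_Ff_\theta\le2P_0(F)+2h(f_\theta)=o(1).$$
Deleting them and renormalizing leaves a mixture at Hellinger distance $o(1)$ from $f_0$. By (3), it has at least $k_0$ components.

Now apply Proposition 6. Use $d\log(1/v_j)\le C\log L$ for $k_0$ components that are not narrow, and (18) for the other $k-k_0$. ∎

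## 6. Spurious maxima attain the bound

**Proposition 10.** Fix $m\ge d+1$ and $r\ge1$. There are constants $c,C$ such that the following holds for every fixed $\kappa>0$. With probability at least
$$\Big(\frac{c\kappa^{m-d}}{1+c\kappa^{m-d}}\Big)^r-o(1),$$
there is a local maximum $\theta$ with $k_0+r$ components, all of size at least $m-\frac14$, such that
$$\ell(\theta)\ge\ell(\tilde\theta_n)+r\gamma_mL-rm\log\kappa-C. \tag{19}$$

*Proof.* Put $\varepsilon=\kappa n^{-m/(m-d)}$. Then $n\varepsilon=\kappa n^{-d/(m-d)}\to0$.

**Step 1: nearly coplanar tuples.** Write $x=(y,z)\in\mathbb R^{d-1}\times\mathbb R$. Fix closed balls $Y_1,\dots,Y_m\subset\mathbb R^{d-1}$ such that any $d$ points from different balls are affinely independent. Small balls around points in general position will do. When $d=1$, the coordinate $y$ is absent and affine functions of $y$ are constants.

Call $(x_1,\dots,x_m)$ *flat* if

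- $y_l\in Y_l$ for all $l$, and $|z_l|\le1$ for $l\le d$;
- $|z_l-\tau(y_l)|\le\varepsilon$ for $l>d$, where $\tau$ is the affine function with $\tau(y_l)=z_l$ for $l\le d$.

Flat tuples lie in a fixed compact set, on which $f_0$ is bounded above and below. So an i.i.d. tuple is flat with probability between $c\varepsilon^{m-d}$ and $C\varepsilon^{m-d}$.

By compactness, any $d$ points of a flat tuple determine $\tau$ on $\bigcup_l Y_l$ to within $C\varepsilon$. Hence, conditionally on any $s$ of its points, a tuple is flat with probability at most $C\varepsilon^{m-\max(s,d)}$.

Take $rm$ disjoint blocks of $\lfloor n/(rm)\rfloor$ observations, and arrange them in $r$ groups of $m$ blocks. In one group, let $Z$ count the flat tuples whose $l$-th point comes from the $l$-th block. Then $\mathbb EZ\ge c\kappa^{m-d}$. Sorting pairs of tuples by the number $s$ of shared points gives
$$\mathbb EZ^2\le(\mathbb EZ)^2+\mathbb EZ\Big(1+C\sum_{s=1}^{m-1}n^{m-s}\varepsilon^{m-\max(s,d)}\Big).$$
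The summands equal $\kappa^{m-d}n^{-s}$ for $s\le d$, and $(n\varepsilon)^{m-s}$ for $s>d$. They all tend to zero. Now use $P(Z>0)\ge(\mathbb EZ)^2/\mathbb EZ^2$ and the independence of the groups. With the probability stated in the proposition, there are $r$ disjoint flat tuples. Let $I_1,\dots,I_r$ be their index sets, and let $I$ be the union of these sets.

**Step 2: the tuples are isolated.** Consider pairs consisting of a flat tuple and a further observation with $|z-\tau(y)|\le\varepsilon L^2$. Their expected number is at most $Cn^m\varepsilon^{m-d}\cdot n\varepsilon L^2=o(1)$. So we may assume that there are none, and that $\Omega_n$ and (2) hold.

Let $\bar x_j$ and $S_j$ be the mean and covariance, with divisor $m$, of tuple $j$. The affine function $z-\tau(y)$ has gradient of length at least one, and is bounded in absolute value by $\varepsilon$ on the tuple. It follows that $\det S_j\le C\varepsilon^2$. It also follows that every observation outside $I_j$ is at $S_j$-Mahalanobis distance at least $L^2-1$ from $\bar x_j$.

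The observations in $I_j$ are at Mahalanobis distance at most $\sqrt{md}$. As in (6), $\det S_j\ge c\Delta^2\ge n^{-C}$.

**Step 3: an interior maximum.** Let $\mathcal V$ be a fixed small closed ball of mean–covariance pairs around $(0,I_d)$. For $\xi=(\nu,\Gamma)\in\mathcal V$, let $\varphi_{j,\xi}$ be the Gaussian with mean $\bar x_j+S_j^{1/2}\nu$ and covariance $S_j^{1/2}\Gamma S_j^{1/2}$. Let $D(\xi)$ be the Kullback–Leibler divergence $\mathrm{KL}(N(0,I_d)\,\|\,N(\nu,\Gamma))$. Consider the mixtures
$$f=\Big(1-\sum_{j=1}^r\frac{N_j}n\Big)f_\vartheta+\sum_{j=1}^r\frac{N_j}n\varphi_{j,\xi_j},\qquad \vartheta\in\mathcal U,\quad |N_j-m|\le\tfrac14,\quad \xi_j\in\mathcal V .$$
The interior of this compact product parametrizes an open subset of the $(k_0+r)$-component parameter space. The following estimates hold uniformly on the product.

- For $i\notin I_j$, we have $\varphi_{j,\xi_j}(X_i)\le n^Ce^{-cL^4}$.
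- For all $i$, we have $e^{-CL^2}\le f_\vartheta(X_i)\le C$.
- For $i\in I_j$, we have $(N_j/n)\varphi_{j,\xi_j}(X_i)\ge c/(n\varepsilon)\to\infty$.

Hence, uniformly,
$$\sum_i\log f(X_i)=\sum_{i\notin I}\log f_\vartheta(X_i)+\sum_{j=1}^r\Big[m\log N_j-N_j-mD(\xi_j)-mL-\frac m2\log\det(2\pi eS_j)\Big]+o(1). \tag{20}$$
Apart from the $o(1)$, this is a sum of separate functions of $\vartheta$, of each $N_j$, and of each $\xi_j$.

Suppose one of these variables lies on the boundary of its range. Move it to the centre, which is $\theta_0$, $m$ or $(0,I_d)$ respectively. The sum then increases by at least a fixed positive amount. For $\vartheta$ this follows from (2), because the first sum in (20) is $\ell(\vartheta)+O(1)$. For the other variables it holds because $m\log N-N$ and $-D(\xi)$ are uniquely maximized at the centres.

So the maximum of the likelihood over the product is attained in its interior, and is a local maximum. Evaluating (20) at $\vartheta=\tilde\theta_n$, $N_j=m$ and $\xi_j=(0,I_d)$ shows that its value is at least $\ell(\tilde\theta_n)-rm\log(n\varepsilon)-C$. This is (19). ∎

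## 7. Order selection

### Proof of Theorem 2

Proposition 9 gives the upper bound. Proposition 10, applied with $m^*$ and arbitrarily large $\kappa$, gives
$$M_{k,m}-\ell(\theta_0)\ge(k-k_0)\gamma_mL-O_P(1).$$
Together with (8), this proves the expansion and settles the cases $\lambda>\gamma_m$ and $\lambda<\gamma_m$.

If $\lambda=\gamma_m$, apply Proposition 10 with $r=1$, and with $\kappa$ so small that $-m^*\log\kappa>C$. Then order $k_0+1$ strictly beats order $k_0$ with probability bounded away from zero. ∎

### Proof of Theorem 3

Let $\lambda=p/2=(d+1)(d+2)/4$. The sequence $\gamma_m$ is nonincreasing. For $d=1$ we have $\gamma_3=\lambda>\gamma_4$. For $d\ge2$,
$$\gamma_{d+4}-\lambda=\frac{d-2}4\ge0,\qquad \lambda-\gamma_{d+5}=\frac{d^2-5d+10}{20}>0 .$$
Thus $\lambda>\gamma_m$ exactly when $m\ge m_d$. If $m<m_d$, the comparison of orders $k_0$ and $k_0+1$ in the proof of Theorem 2 shows inconsistency for every $K>k_0$.

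Let $m\ge m_d$. For any fixed $a$, (8) and Proposition 9 show that whp $k_0$ beats every other order $k\le L^a$. Here we use $k\le(k_0+1)(k-k_0)$ for $k>k_0$. It remains to exclude $k>L^a$. We combine the EM inequality [6] with a weighted union bound, as in two-part coding.

*A net within each label.* Let $\varphi$ and $\bar\varphi$ have the same label. Under either density, $\mathbb E|X|^2\le(d+1)L^2$. So (9) gives $\int\rho_{\bar\varphi}^2\,\varphi\le C$ and $\int\rho_\varphi^2\,\bar\varphi\le C$.

In affine coordinates that make $\bar\varphi$ standard, $\varphi$ is therefore $N(\nu,\Gamma)$ with $|\nu|^2+\operatorname{tr}\Gamma+\operatorname{tr}\Gamma^{-1}\le C$. This is a fixed compact set of dimension $p-1$, on which KL is at most $C$ times squared Euclidean distance. Also, KL is affine invariant. Hence for each label $Q$ and integer $t\ge1$ there is a set $\mathcal N_{Q,t}$ of at most $Ct^{p-1}$ Gaussians such that every $\varphi$ with label $Q$ has $\mathrm{KL}(\varphi\|\varphi')\le t^{-2}$ for some $\varphi'\in\mathcal N_{Q,t}$.

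*Rounding a root.* Let $\theta$ be a root of any order $k$, with all $N_j\ge m-\frac12$ and with labels $Q_j$. Put $t_j=\lceil\sqrt{N_j}\rceil$, choose $\varphi_j'\in\mathcal N_{Q_j,t_j}$ as above, and let $g=\sum_j(t_j^2/n)\varphi'_j$. Jensen's inequality, with the posterior probabilities $N_jw_{ij}$, gives
$$\sum_i\log\frac g{f_\theta}(X_i)\ge\sum_{i,j}N_jw_{ij}\log\frac{t_j^2\varphi_j'(X_i)}{N_j\varphi_j(X_i)}=\sum_jN_j\Big[\log\frac{t_j^2}{N_j}-\mathrm{KL}(\varphi_j\|\varphi_j')\Big].$$
The equality holds by (5), because $\log(\varphi_j'/\varphi_j)$ is a quadratic polynomial. For $N\ge1$ and $t=\lceil\sqrt N\rceil$,
$$t^2-N-N\log(t^2/N)\le\frac{(t^2-N)^2}{2N}\le\frac92 .$$
Since also $N_j\,\mathrm{KL}(\varphi_j\|\varphi_j')\le1$, we obtain
$$\Lambda(\theta)\le G(g/f_0-1)+6k. \tag{21}$$

*A union bound over all orders.* Give each triple $(Q,t,\varphi')$, with $t\le n$ and $\varphi'\in\mathcal N_{Q,t}$, the weight $\omega=L^{-C_3}v_Q^dt^{-p}$. By (11), the weights sum to at most $1/L$ when $C_3$ is large.

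Every finite sequence of triples defines a function $g$ as above. By (14), the probability that some sequence has $G(g/f_0-1)>\sum_j\log(1/\omega_j)$ is at most $\sum_{k\ge1}L^{-k}=o(1)$. So by (21), whp every root under consideration satisfies
$$\Lambda(\theta)\le\sum_j\big[d\log(1/v_{Q_j})+\lambda\log N_j\big]+Ck\log L. \tag{22}$$

We claim that
$$d\log(1/v_{Q_j})\le\gamma_m\log(n/N_j)+C\log L .$$
By (17) and (12), $N_j\le L^C(1+nv_{Q_j})$. If $nv_{Q_j}\ge1$, the claim follows because $d\le\gamma_m$. Otherwise $N_j\le L^C$, and the claim follows from (17) and (13).

Substitute the claim into (22), and use $\sum_j\log(1/\alpha_j)\ge k\log k$. This gives
$$\Lambda(\theta)-\lambda kL\le-(\lambda-\gamma_m)\,k\log k+Ck\log L ,$$
where $C$ does not depend on $k$ or $a$. Choose $a\ge2$ so large that the right side is at most $-k$ for all $k>L^a$. For these orders it is below $-L^2$. By (8), the corresponding value at order $k_0$ is at least $-\lambda k_0L$. So whp $k_0$ also beats every $k>L^a$. ∎
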